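# The exact order of the size distortion of bootstrap tests of many moment inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the test of $p$ moment inequalities that compares the largest of $p$ Studentized sample means with a multiplier or empirical bootstrap critical value. The correlations between the inequalities are arbitrary. When the standardized data are bounded by $K$, we show that the error in size is $O(K\log^{3/2}(pn)/\sqrt n)$. A lower bound shows that this order is exact whenever $p$ is at least a positive power of $n$. In particular, the tests control size uniformly if and only if $\log p=o(n^{1/3})$. The best earlier sufficient condition was $\log p=o(n^{1/5})$. We also find the exact order under exponential tails and under polynomial moments, and extend the upper bounds to vanishing levels and to inequality selection. The main tool is a new comparison between the quantiles of the maximum of a sum of bounded vectors and those of its Gaussian counterpart.

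## 1. Introduction

Entry games, discrete choice models and dynamic models of competition often produce more moment inequalities than observations. Many of these inequalities are nearly copies of one another. Bootstrap critical values are attractive here because they adapt to such redundancy. A theory for them should therefore allow correlations arbitrarily close to one.

Let $X_1,\dots,X_n$ be i.i.d. random vectors in $\mathbb R^p$ with mean $\mu$. The hypothesis of interest is
$$H_0:\ \mu_j\le 0\quad\text{for all } j=1,\dots,p.$$
Chernozhukov, Chetverikov and Kato (2019), henceforth CCK, proposed to reject when the largest $t$-statistic exceeds a multiplier bootstrap (MB) or empirical bootstrap (EB) critical value. Their Theorems 4.3 and 4.4 bound the error in size by $Cn^{-c}$ with an unspecified $c>0$. For bounded data they require $\log^7(pn)\le Cn^{1-c}$. The union bound test of their Theorem 4.1 needs only the third power of $\log p$. This leaves open how many inequalities the bootstrap tests can handle, and how accurate they are.

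We answer both questions. For standardized data bounded by $K$, the worst-case size distortion has exact order
$$K\log^{3/2}(pn)/\sqrt n.$$
Under the fourth moment envelope $B_n$ used by CCK, it has exact order $B_n\{\log^5(pn)/n\}^{1/4}$. The upper bounds hold for all $n$ and $p$. The lower bounds hold for $p\ge n^a$, with any fixed $a>0$. For smaller $p$ we do not claim that $\log(pn)$ is the right logarithm.

The proof has two parts. First, we regularize the solution of the heat equation by an infimal or supremal convolution. This creates a surplus proportional to a Fisher information. By log-concavity, the surplus absorbs the remainder in Stein's method, except for a one-dimensional term. Second, we show that the bootstrap quantile concentrates as a function of the data. Its location can then be read off the unconditional law of a multiplier statistic. The sample and population covariance matrices are never compared.

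The closest work is the following.

- **Gaussian approximation.** For unrestricted covariance, the rate $(\log^5(pn)/n)^{1/4}$ of Chernozhukov, Chetverikov, Kato and Koike (2022) was improved to nearly $n^{-1/3}$ by Gao and Zhang (2026). Lopes and Masini (2026) obtain $n^{-1/2}\log^{5/2}p\,\log n$ for bounded data, and also treat the bootstrap. Chernozhukov, Chetverikov, Kato and Koike (2026), henceforth CCKK, obtain $n^{-1/2}\log^{3/2}p\,\sqrt{\log n}$ and conjecture that the last factor is unnecessary. For nondegenerate covariance, Aronow and Lopatto (2026) obtain a bound without such a factor.
- **Bootstrap tests.** Chernozhukov and Chetverikov (2026) show that, for bounded data, the MB test has size $\alpha(1+o(1))$ if $\log(pn/\alpha)=o(n^{1/5})$. They reach $o(n^{1/3})$ when all correlations are bounded away from one. Theorem 3.2 below removes that restriction and also covers the EB test.
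- **Marginal moments.** Su and Zhao (2026) show that, under arbitrary correlations, marginal polynomial moments permit Gaussian approximation of self-normalized sums only for polynomial $p$. Our polynomial moment conditions are therefore placed on the envelope, as in CCK.

Several devices below are borrowed. Logistic smoothing, clipping and conditional truncation are used by CCKK. Rank-free bounds on third derivatives appear there and in Gao and Zhang (2026). The Slepian–Stein interpolation for maxima is from Chernozhukov, Chetverikov and Kato (2013). The selection argument for two-step tests is that of CCK. Rare perturbations of a common component, which drive our lower bound, are used against Gaussian approximation by Su and Zhao (2026).

Section 2 defines the test statistic. Section 3 gives the upper bounds and Section 4 the lower bounds. All proofs are in the Appendix.

### 1.1. Notation and convention

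We assume $n,p\ge2$ and write $\|x\|=\max_j|x_j|$ and $\mathbf 1=(1,\dots,1)^T$. The derivative in direction $v$ is $\partial_v$. The $(1-\gamma)$-quantile of a random variable $V$ is $q_\gamma(V)=\inf\{y:\mathrm P(V>y)\le\gamma\}$. Probability and expectation given the data are $\mathrm P^*$ and $\mathrm E^*$. Unless stated otherwise, $c$ and $C$ are positive universal constants that may change between occurrences.

## 2. Test statistic

Assume $0<\sigma_j^2=\mathrm{Var}(X_{1j})<\infty$, and put $Z_{ij}=(X_{ij}-\mu_j)/\sigma_j$. Let $\hat\mu_j=n^{-1}\sum_iX_{ij}$ and $\hat\sigma_j^2=n^{-1}\sum_i(X_{ij}-\hat\mu_j)^2$. The test statistic and its centered version are
$$T=\max_j\frac{\sqrt n\,\hat\mu_j}{\hat\sigma_j},\qquad \bar T=\max_j\frac{\sqrt n(\hat\mu_j-\mu_j)}{\hat\sigma_j}.$$
Under $H_0$ we have $T\le\bar T$, with equality if $\mu=0$. Any convention may be used when some $\hat\sigma_j$ vanishes.

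The infeasible Gaussian critical value is $c_0(\alpha)=q_\alpha(\max_jY_j)$, where $Y\sim N(0,\mathrm E[Z_1Z_1^T])$. It satisfies $c_0(\alpha)\le\sqrt{2\log(p/\alpha)}$.

## 3. Critical values

### 3.1. Gaussian approximation

**Theorem 3.1 (Quantiles of maxima).** *Let $\xi_1,\dots,\xi_n$ be independent centered random vectors in $\mathbb R^p$ with $\|\xi_i\|\le b$. Suppose that the covariance matrix $\Sigma$ of $S=\sum_i\xi_i$ has unit diagonal, and let $Y\sim N(0,\Sigma)$. Let $L\ge\log(pn)$ satisfy $bL^{3/2}\le c$. Then for all $a\in\mathbb R^p$ and $\gamma\in[e^{-L},3/4]$,*
$$\Big|q_\gamma\Big(\max_j(S_j-a_j)\Big)-q_\gamma\Big(\max_j(Y_j-a_j)\Big)\Big|\le CbL.$$

**Comment 3.1 (Relation to the conjecture of CCKK).** Apply the theorem to $(S,-S)$ and use Gaussian anti-concentration (CCKK, Lemma 1). If $b\log^{3/2}(pn)\le c$, this gives
$$|\mathrm P(S\in A)-\mathrm P(Y\in A)|\le Cb\,\mathrm E\|Y\|\log(pn)$$
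for every rectangle with $\mathrm P(Y\in A)\ge1/3$. When $p$ is at least a power of $n$, this is the conjectured order for the rectangles that arise in testing. We do not prove the conjecture for all $p$ and all rectangles.

### 3.2. One-step methods

Let $\epsilon_1,\dots,\epsilon_n$ be i.i.d. $N(0,1)$ and independent of the data. Let $X_1^*,\dots,X_n^*$ be i.i.d. draws from the empirical distribution. Put
$$W_j^{MB}=\frac{\sum_i\epsilon_i(X_{ij}-\hat\mu_j)}{\sqrt n\,\hat\sigma_j},\qquad W_j^{EB}=\frac{\sum_i(X^*_{ij}-\hat\mu_j)}{\sqrt n\,\hat\sigma_j}.$$
Throughout, $B$ is either $MB$ or $EB$. For nonempty $J\subset\{1,\dots,p\}$, let $c_J^B(\alpha)$ be the conditional $(1-\alpha)$-quantile of $\max_{j\in J}W_j^B$, and let $c^B_\emptyset(\alpha)=0$. The one-step critical value $c^B(\alpha)$ corresponds to $J=\{1,\dots,p\}$.

**Theorem 3.2 (One-step methods, bounded data).** *Suppose $\|Z_1\|\le K$. Let $\alpha\in(0,2/3]$ and $L=\log(pn/\alpha)$, and assume $KL^{3/2}\le c\sqrt n$. Then*
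$$\mathrm P\big(|c^B(\alpha)-c_0(\alpha)|>CKL/\sqrt n\big)\le e^{-2L},\tag{1}$$
$$\left|\frac{\mathrm P(\bar T>c^B(\alpha))}{\alpha}-1\right|\le C(1+|c_0(\alpha)|)\frac{KL}{\sqrt n}\le C'\frac{KL^{3/2}}{\sqrt n}.\tag{2}$$

The right side of (2) has the same dependence on $\log(pn/\alpha)$ and $n$ as the bound for the union bound test in Theorem 4.1 of CCK has on $\log(p/\alpha)$ and $n$. Unlike that bound, (2) is two-sided.

For unbounded data, let $K\ge1$ satisfy at least one of the following conditions:

**(E)** $\mathrm E[\|Z_1\|^21\{\|Z_1\|>K\}]\le K^2\log(pn)/n$.

**(M)** $\mathrm P(|Z_{1j}|>Kx)\le n^{-2x}$ for all $x\ge1$ and all $j$.

Define
$$\rho=K\log^{3/2}(pn)/\sqrt n.$$

**Theorem 3.3 (One-step methods, general data).** *Assume (E) or (M), and let $\alpha\in(0,1/2)$. Under $H_0$,*
$$\mathrm P(T>c^B(\alpha))\le\alpha+C\rho.$$
*If $\mu=0$, then $|\mathrm P(T>c^B(\alpha))-\alpha|\le C\rho$.*

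**Comment 3.2 (Primitive conditions).** If $\mathrm E\|Z_1\|^q\le\bar B^q$ with $q>2$, then (E) holds with $K=\bar B\{n/\log(pn)\}^{1/q}$. If $\mathrm E\exp(|Z_{1j}/\bar B|^r)\le2$ for all $j$, with $r\ge1$, then (M) holds with $K=\bar B(3\log n)^{1/r}$. Both claims follow from Markov's inequality.

**Comment 3.3 (Comparison with CCK).** Let $B_n=(\mathrm E\|Z_1\|^4)^{1/4}$ and $M_{n,k}=\max_j(\mathrm E|Z_{1j}|^k)^{1/k}$. CCK assume
$$(M_{n,3}^3\vee M_{n,4}^2\vee B_n)^2\log^{7/2}(pn)\le C_1n^{1/2-c_1}.$$
With $q=4$ we have $\rho=B_n\{\log^5(pn)/n\}^{1/4}$, which is then at most $C_1^{1/2}n^{-c_1/2}$. Thus Theorem 3.3 contains their Theorem 4.3. For Gaussian data their condition is $\log^9p\le Cn^{1-c}$, while ours is $\log^3p\,\log n=o(n)$.

### 3.3. Two-step methods

For $0<\beta_n<\alpha/2$, the two-step critical value of CCK is
$$c^{B,2S}(\alpha)=c^B_{\hat J}(\alpha-2\beta_n),\qquad \hat J=\{j:\sqrt n\hat\mu_j/\hat\sigma_j>-2c^B(\beta_n)\}.$$

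**Theorem 3.4 (Two-step methods).** *Assume (E) or (M), and let $\alpha\in(0,1/2)$. Under $H_0$,*
$$\mathrm P(T>c^{B,2S}(\alpha))\le\alpha+C\rho/(1-2\alpha).$$
*If $\mu=0$, this probability is also at least $\alpha-2\beta_n-C\rho/(1-2\alpha)$.*

No lower bound on $\beta_n$ is needed.

## 4. Sharpness

A lower bound for Gaussian approximation does not imply that a bootstrap test over-rejects. The next result concerns the test itself.

**Theorem 4.1 (Over-rejection).** *Fix $\alpha\in(0,1/2)$ and $a>0$. There are $c,K_0>0$, depending only on $\alpha$ and $a$, with the following property. If $p\ge n^a$, $K\ge K_0$ and $\rho\le c$, then some symmetric distribution with*
$$\mu=0,\qquad\|Z_1\|\le K,\qquad \mathrm P(\|Z_1\|>1)\le\log(pn)/n$$
*satisfies $\mathrm P(T>c^B(\alpha))\ge\alpha+c\rho$ for both bootstraps.*

**Corollary 4.1 (Exact order).** *Fix $\alpha\in(0,1/2)$, $a>0$, $r\ge1$ and $q>2$. Let $p\ge n^a$ and $L=\log(pn)$. Over the null distributions in each class below, the supremum of $\mathrm P(T>c^B(\alpha))-\alpha$ lies between two positive multiples of the stated rate, provided the rate is small enough. The constants depend only on $\alpha,a,r,q$. For fixed $\bar B$, the supremum tends to zero if and only if the last column holds.*

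| Class | Rate | Condition |
|---|---|---|
| $\Vert Z_1\Vert\le\bar B$, with $\bar B\ge K_0$ | $\bar BL^{3/2}n^{-1/2}$ | $\log^3p=o(n)$ |
| $\max_j\mathrm E\exp(\lvert Z_{1j}/\bar B\rvert^r)\le2$, with $\bar B\ge2$ | $\bar BL^{3/2}(\log n)^{1/r}n^{-1/2}$ | $\log^3p\,(\log n)^{2/r}=o(n)$ |
| $\mathrm E\Vert Z_1\Vert^q\le\bar B^q$, with $\bar B\ge2$ | $\bar BL^{3/2-1/q}n^{-1/2+1/q}$ | $\log p=o(n^{(q-2)/(3q-2)})$ |

**Comment 4.1 (Bootstrap versus union bound).** With bounded $B_n$, the union bound test controls size when $\log p=o(n^{1/3})$, by Theorem 4.1 of CCK. The bootstrap tests do so uniformly only when $\log p=o(n^{1/5})$. The gap between the two methods is therefore real under polynomial moments, although it disappears for bounded data. The exponent $(q-2)/(3q-2)$ is already known to govern Gaussian approximation; see CCKK and Chernozhukov and Chetverikov (2026).

## Appendix A. Proofs

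### A.1. Technical tools

We use the inequalities of Bernstein and Hoeffding, and Prékopa's theorem that marginals of log-concave functions are log-concave.

**Lemma A.1.** *Let $Y$ be centered normal in $\mathbb R^p$ with unit variances. Put $H(y)=\mathrm P(\max_jY_j>y)$ and $f=-H'$.*

*(i) $f(y)\le(1+y_+)H(y)$ and $f\le C\sqrt{\log p}$.*

*(ii) If $0<\gamma\le\gamma'\le3/4$, then $H^{-1}(\gamma)-H^{-1}(\gamma')\le C\sqrt{\log(p/\gamma)}\,(\gamma'-\gamma)/\gamma$.*

*(iii) Suppose $|q_\gamma(V)-H^{-1}(\gamma)|\le x$ for all $\gamma\in(0,2/3]$ that are multiples of $1/n$. Then $|\mathrm P(V>y)-H(y)|\le C(x\sqrt{\log p}+1/n)$ whenever $H(y)\le0.65$.*

*Proof.* (i) We follow Chernozhukov, Chetverikov and Kato (2015). Let $\phi$ and $\Phi$ be the standard normal density and distribution function. After deleting repeated coordinates,
$$f(y)/\phi(y)=\sum_j\mathrm P\big(Y_k-\Sigma_{jk}Y_j\le(1-\Sigma_{jk})y\ \text{ for all }k\big),$$
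where $\Sigma$ is the covariance matrix of $Y$. The right side is nondecreasing in $y$. Hence $f\le H\phi/(1-\Phi)\le(1+y_+)H$. The second bound follows from $H(y)\le\min\{1,pe^{-y_+^2/2}\}$.

(ii) The function $-\log(1-H)$ is convex. At $y_1=\sqrt{2\log(4p/\gamma)}$ it is at most $\gamma/2$. If $\gamma\le H(y)\le3/4$, then $y\ge-1$, and convexity gives $4f(y)\ge\gamma/\{2(y_1+1)\}$.

(iii) For a grid point $\gamma\ge H(y-x)$ we have $\mathrm P(V>y)\le\gamma$. For a grid point $\gamma<H(y+x)$ we have $\mathrm P(V>y)>\gamma$. Take the nearest such points and use (i). If one of them does not exist, the corresponding bound is trivial. ∎

**Lemma A.2.** *If $\mathrm Ee^{sV}\le e^{\nu s^2/2}$ for all $s$, and $0<F\le\beta$, then $\mathrm E[VF]\le\mathrm E[F]\sqrt{2\nu\log(\beta/\mathrm EF)}$.*

*Proof.* By Jensen's inequality, $\exp(s\mathrm E[VF]/\mathrm EF)\le\mathrm E[e^{sV}F]/\mathrm EF\le\beta e^{\nu s^2/2}/\mathrm EF$. Optimize over $s>0$. ∎

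**Lemma A.3.** *Let $\zeta$ be a bounded function of $n$ independent variables, and let $\zeta_i$ be a function of all but the $i$th. Suppose $|\zeta-\zeta_i|\le h$ and $\sum_i(\zeta-\zeta_i)^2\le\nu$. Then $\mathrm P(|\zeta-\mathrm E\zeta|>\nu/h+hx)\le2e^{-x}$ for $x>0$.*

*Proof.* Theorem 6.6 of Boucheron, Lugosi and Massart (2013) states that, for all real $s$,
$$s\mathrm E[\zeta e^{s\zeta}]-\mathrm E[e^{s\zeta}]\log\mathrm E[e^{s\zeta}]\le\sum_i\mathrm E\big[e^{s\zeta}\{e^{-s(\zeta-\zeta_i)}+s(\zeta-\zeta_i)-1\}\big].$$
For $|s|\le1/h$ the right side is at most $\nu s^2\mathrm Ee^{s\zeta}$. So the derivative of $s^{-1}\log\mathrm Ee^{s\zeta}$ is at most $\nu$, and $\log\mathrm Ee^{s(\zeta-\mathrm E\zeta)}\le\nu s^2$. Apply Markov's inequality with $s=\pm1/h$. ∎

**Lemma A.4.** *Let $L\ge\log(pn)$, $\varepsilon=e^{-10L}$ and $1\le\beta\le\sqrt n$. Put $\varphi(x)=1-(1+\sum_je^{\beta x_j})^{-1}$ and $\varphi_j=\partial_j\varphi$.*

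*(i) $1\{\max_jx_j>11L/\beta\}-\varepsilon\le\varphi(x)\le1\{\max_jx_j>-11L/\beta\}+\varepsilon$.*

*(ii) The functions $1-\varphi$ and $\varphi_j$ are log-concave, and*
$$0<\varphi_j\le\beta e^{-\beta|x_j|},\quad\sum_j\varphi_j\le\beta,\quad\sum_k|\partial_k\varphi_j|\le3\beta\varphi_j,\quad\partial_k\varphi_j\le0\ \ (k\ne j).$$

*(iii) For $u_1,\dots,u_p\in(0,\beta]$ and $r\in\{1/2,1\}$, we have $\sum_ju_j\log^r(\beta/u_j)\le(11L)^r(\sum_ju_j+\varepsilon)$.*

*Proof.* Parts (i) and (ii) follow from the definition and from $\varphi_j=\beta e^{\beta x_j}(1+\sum_ke^{\beta x_k})^{-2}$. In (iii), the logarithm is at most $11L$ when $u_j\ge\varepsilon/p$. Each remaining term is at most $(\varepsilon/p)(11L)^r$, because $u\log^r(\beta/u)$ increases on $(0,\beta/e]$. ∎

### A.2. Proof of Theorem 3.1

Note that $b\ge n^{-1/2}$. Put
$$\varepsilon=e^{-10L},\qquad\beta=\kappa/b,\qquad\delta=24L/\beta,$$
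where $\kappa\in(0,1)$ is a small universal constant fixed in Steps 3 and 4. Until the end of Step 4, constants do not depend on $\kappa$. The constant $c$ of the theorem is chosen last. In particular, we may assume $\beta\ge1$ and $\delta\le1/2$.

By Bernstein's inequality there is $C_1\ge2$ such that
$$\mathrm P\Big(\max_j(\sqrt{1-t}\,S_j+\sqrt t\,Y_j)>C_1\sqrt L-4\Big)\le\varepsilon,\qquad t\in[0,1].\tag{3}$$
By translation, assume $\min_ja_j=0$. Replacing $a_j$ by $\min(a_j,C_1\sqrt L)$ changes the tail probabilities of both maxima by at most $\varepsilon$ on $[-4,\infty)$. This does not affect (19) below, from which the theorem follows. So we assume $0\le a_j\le C_1\sqrt L$.

**Step 1 (Regularization).** Let $u(t,x)=\mathrm E\varphi(x+\sqrt tY)$ and $u_j=\partial_ju$. Then $2\partial_tu=\Delta u$, where $\Delta=\sum_{j,k}\Sigma_{jk}\partial_j\partial_k$. Each $\log u_j$ is concave in $x$ and $3\beta$-Lipschitz for $\|\cdot\|$.

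Let $\lambda=\pm1/(12\beta)$. Both signs are treated together, and $\pm$ denotes the sign of $\lambda$. By the contraction principle, the equations
$$x'_j+\lambda\log(u_j(t,x')/\beta)=x_j,\qquad j=1,\dots,p,\tag{4}$$
have a unique solution $x'=x'(t,x)$. Define
$$U(t,x)=u(t,x')+\lambda\sum_ju_j(t,x').$$

At the point $(t,x')$, put
$$A=\nabla^2u,\qquad D=\mathrm{diag}(u_j),\qquad R=\lambda D^{-1}A,\qquad\Pi=(I+R)^{-1}.$$
The absolute row sums of $R$ are at most $1/4$, so those of $\Pi-I$ are at most $1/3$. Both matrices are self-adjoint for the inner product $(v,w)_D=v^TDw$. The implicit function theorem gives $\partial x'/\partial x=\Pi$. It also shows that $U$ is smooth with bounded derivatives, since all derivatives of $\log u_j$ are bounded. Differentiating $U$ and using (4) gives
$$U_j:=\partial_jU=u_j(t,x'),\qquad\partial_tU=(\partial_tu)(t,x'),\qquad\nabla^2U=A\Pi.$$

Define the quadratic form $\mathcal I(v)=\sum_j(\partial_vU_j)^2/U_j$. With $w=R\Pi v$,
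$$\mathcal I(v)=\lambda^{-2}(w,w)_D,\qquad v^T(A-\nabla^2U)v=\lambda^{-1}(w,(I+R)w)_D.$$
Let $\mathcal I=\sum_i\mathrm E\,\mathcal I(\xi_i)$, a function of $(t,x)$, and let $\mathcal S=2\partial_tU-\Delta U$. The eigenvalues of $R$ lie in $[-1/4,1/4]$, so
$$\tfrac34|\lambda|\,\mathcal I\le\pm\mathcal S\le\tfrac54|\lambda|\,\mathcal I.\tag{5}$$

Next we compare $U$ with $u$. The function $F(z)=u(t,z)+\lambda\beta\sum_je^{(x_j-z_j)/\lambda}$ has $x'$ as its only critical point, and $F(x')=U(t,x)$. We have
$$\partial_jF(z)=u_j(t,z)-u_j(t,x')e^{(x_j'-z_j)/\lambda}.$$
Since $1/|\lambda|>3\beta$, the derivative $\pm\partial_jF(z)$ has the sign of $z_j-x'_j$ whenever $|z_j-x_j'|=\|z-x'\|>0$. The minimum of $\pm F$ over any cube centered at $x'$ is therefore interior, so $x'$ is a global minimizer.

Compare with $z=x\pm(\delta/2)\mathbf 1$, and note from (4) that $\pm(x'-x)\ge0$ coordinatewise. For both signs this gives
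$$u(t,x-\tfrac\delta2\mathbf 1)-\tfrac\varepsilon2\le U(t,x)\le u(t,x+\tfrac\delta2\mathbf 1)+\tfrac\varepsilon2.\tag{6}$$

**Step 2 (Third derivatives).** Move $x$ along a line with direction $v$, and let dots denote derivatives along it. Put $\ell_j=\log U_j$. Then $\dot\ell=D^{-1}A\Pi v$, so $\|\dot\ell\|\le4\beta\|v\|$.

By concavity of $\log u_j$, we have $\ddot\ell=D^{-1}A\ddot x'-\nu$ for a vector $\nu$ with nonnegative entries. By (4), $\ddot x'=-\lambda\ddot\ell$. Hence $\ddot\ell=-\Pi\nu$. Since $D\Pi$ is symmetric,
$$\sum_jU_j|\ddot\ell_j|\le\frac43\sum_jU_j\nu_j,\qquad-\sum_jU_j\ddot\ell_j=\sum_jU_j\nu_j(\Pi\mathbf 1)_j\ge\frac23\sum_jU_j\nu_j.$$
Now $\partial_v^2U_j=U_j(\dot\ell_j^2+\ddot\ell_j)$, so
$$\sum_j|\partial_v^2U_j|\le\mathcal Q(v):=3\mathcal I(v)-2\partial_{\mathbf 1}\partial_v^2U,\qquad\mathcal I(v)\le\mathcal Q(v).\tag{7}$$
The form $\mathcal Q$ is quadratic, so polarization gives $\sum_j|\partial_v\partial_wU_j|\le\{\mathcal Q(v)+\mathcal Q(w)\}/2$.

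For a bounded function $F$, write $\bar F(x)=\int F(x+r\mathbf 1)\frac\beta2e^{-\beta|r|}dr$. Then $|\partial_{\mathbf 1}\bar F|\le\beta\overline{|F|}$. For $\|v\|,\|w\|\le b$, inequality (7) yields
$$|\partial_w\partial_v^2V|\le b\,\bar{\mathcal Q}(v)\qquad\text{for }V=\bar U\text{ and }V=\beta^{-1}\partial_{\mathbf 1}\bar U.\tag{8}$$
Direct differentiation gives $|\partial_w\mathcal I(v)|\le8\kappa\sum_j|\partial_v\partial_wU_j|+4\kappa\mathcal I(v)$. Together with (8), this shows that
$$|\partial_w\bar{\mathcal Q}(v)|\le C\kappa\{\bar{\mathcal Q}(v)+\bar{\mathcal Q}(w)\}.\tag{9}$$

**Step 3 (Stein's identity).** For $t\in[0,1]$ and $y\in\mathbb R$, let
$$x_t=\sqrt{1-t}\,S-a-y\mathbf 1,\qquad\langle F\rangle=\mathrm E\bar F(t,x_t),\qquad g=g_\pm=\langle U\rangle.$$
Primes on functions of $(t,y)$ denote derivatives in $y$. Thus $g'=-\langle\partial_{\mathbf 1}U\rangle<0$, and $|\langle F\rangle'|\le\beta\langle|F|\rangle$.

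Put $\mathcal Q=\sum_i\mathrm E\mathcal Q(\xi_i)=3\mathcal I-2\partial_{\mathbf 1}\Delta U$. For $0<t<1$, define
$$\mathcal E=(1-t)^{-1/2}\mathrm E[S^T\nabla\bar U(t,x_t)]-\langle\Delta U\rangle.$$
Then
$$2\partial_tg=\langle\mathcal S\rangle-\mathcal E.\tag{10}$$
We claim that
$$|\mathcal E|\le C_2b\langle\mathcal Q\rangle,\qquad|\mathcal E'|\le C_2\kappa\langle\mathcal Q\rangle.\tag{11}$$

Let $x^i=x_t-\sqrt{1-t}\,\xi_i$, and let $\tilde\xi_i$ be an independent copy of $\xi_i$. Put $m_i=\mathrm E[\bar{\mathcal Q}(\tilde\xi_i)(x^i)]=\mathrm E[\bar{\mathcal Q}(\xi_i)(x^i)]$. By (9) and Gronwall's inequality, $\bar{\mathcal Q}(\xi_i)+\bar{\mathcal Q}(\tilde\xi_i)$ is bounded on the segment $[x^i,x_t]$ by $C$ times its value at $x^i$.

Take $V$ as in (8). Since $\xi_i$ is centered and independent of $x^i$,
$$(1-t)^{-1/2}\mathrm E[\xi_i^T\nabla V(x_t)]=\int_0^1\mathrm E\,\partial^2_{\xi_i}V(x^i+r\sqrt{1-t}\,\xi_i)\,dr.$$
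By (8), this quantity and $\mathrm E\,\partial_{\tilde\xi_i}^2V(x_t)$ are both within $Cbm_i$ of $\mathrm E\,\partial^2_{\xi_i}V(x^i)=\mathrm E\,\partial^2_{\tilde\xi_i}V(x^i)$.

By (9) again, $|\mathrm E[\bar{\mathcal Q}(\tilde\xi_i)(x_t)]-m_i|\le C\kappa m_i$. For small $\kappa$ this gives $\sum_im_i\le2\langle\mathcal Q\rangle$. Summing over $i$ for the two choices of $V$ proves (11).

**Step 4 (Two differential inequalities).** We have $\partial_ku_j\le0$ for $k\ne j$, and $\Sigma_{jk}\le1=\Sigma_{jj}$. Gaussian integration by parts and Lemma A.2 therefore give
$$\partial_{\mathbf 1}u_j\le\sum_k\Sigma_{jk}\partial_ku_j=t^{-1/2}\mathrm E[Y_j\varphi_j(x+\sqrt tY)]\le u_j\sqrt{2\log(\beta/u_j)/t}.\tag{12}$$
Also $\partial_v\partial_{\mathbf 1}U=\sum_j(\Pi v)_j\,\partial_{\mathbf 1}u_j(t,x')$. By Lemma A.4(iii), whenever $\Pi v$ has nonnegative entries,
$$\partial_v\partial_{\mathbf 1}U\le C\|v\|\sqrt{L/t}\,(\partial_{\mathbf 1}U+\varepsilon).\tag{13}$$
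Write $\psi=-g'+\varepsilon$. Taking $v=\mathbf 1$ gives the first inequality:
$$g''\le C\sqrt{L/t}\;\psi.\tag{14}$$

For the second, we bound $\langle\mathcal Q\rangle$ by using the approximate scale invariance of $U$. Let $\chi=x^T\nabla U+2t\partial_tU$. With $V=x'+\sqrt tY$,
$$\chi=\sum_j\mathrm E[V_j\varphi_j(V)]+\sum_j(x_j-x_j')U_j.$$
By Lemma A.4(ii), $|V_j|\le\beta^{-1}\log(\beta/\varphi_j(V))$. Jensen's inequality and (4) then give
$$|\chi|\le2\beta^{-1}\sum_jU_j\log(\beta/U_j)\le C\beta^{-1}L(\partial_{\mathbf 1}U+\varepsilon).$$
Hence $|\langle\chi\rangle'|\le CL\psi$.

Put $z=a+y\mathbf 1$ and $N=\mathrm E\int r\,\partial_{\mathbf 1}U(t,x_t+r\mathbf 1)\frac\beta2e^{-\beta|r|}dr$. The derivative of the kernel in $N$ is bounded by $(1+\beta|r|)\frac\beta2e^{-\beta|r|}$. Splitting the integral at $|r|=\delta$ and using $\partial_{\mathbf 1}U\le\beta$ gives $|N'|\le CL\psi$. Expanding $\langle\chi\rangle$ yields
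$$\langle\Delta U\rangle=\langle\partial_zU\rangle+\langle\chi\rangle-N-(1-t)\mathcal E-t\langle\mathcal S\rangle.$$
Differentiate in $y$, and use (5) and (11):
$$-\langle\partial_{\mathbf 1}\Delta U\rangle\le-\langle\partial_z\partial_{\mathbf 1}U\rangle+CL\psi+C_2\kappa\langle\mathcal Q\rangle+\langle\mathcal I\rangle.$$

Suppose $-2\le y\le C_1\sqrt L+1$, so that $\|z\|\le z_0:=3C_1\sqrt L$. The entries of $\Pi(2z_0\mathbf 1-z)$ are nonnegative. So (13) gives $-\langle\partial_z\partial_{\mathbf 1}U\rangle\le-2z_0g''+CLt^{-1/2}\psi$. If $C_2\kappa\le1/4$, we conclude that
$$\langle\mathcal Q\rangle\le10\langle\mathcal I\rangle-8z_0g''+CLt^{-1/2}\psi.$$
On the other hand, (5), (10) and (11) give
$$\pm2\partial_tg\ge\frac{b}{16\kappa}\langle\mathcal I\rangle-C_2b\langle\mathcal Q\rangle.$$
Fix $\kappa\le1/(160C_2)$, so that the total coefficient of $\langle\mathcal I\rangle$ is nonnegative. With $\tau=4C_2bz_0$ we obtain
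$$\pm\partial_tg_\pm\ge\tau g_\pm''-C\delta t^{-1/2}\psi,\qquad-2\le y\le C_1\sqrt L+1.\tag{15}$$
From now on $\delta$ and $\tau\sqrt L$ are constant multiples of $bL$.

**Step 5 (A one-dimensional argument).** Let $G(t,y)=\mathrm Eu(t,x_t)$. By (6) and the tail of the kernel,
$$G(t,y+\delta)-\varepsilon\le g_\pm(t,y)\le G(t,y-\delta)+\varepsilon.\tag{16}$$
In the rest of this proof, put
$$H=G(1,\cdot),\qquad\omega=-H'+\varepsilon,\qquad d_\pm=g_\pm-H.$$
Define $y_*$ by $H(y_*)=7/8$. Since $\min_ja_j=0$ and $\delta\le1/2$, we have $y_*\ge-2$.

By (12) and Lemma A.4(iii), $\omega'\ge-C\sqrt L\,\omega$. Since $-H'$ integrates to one, this implies $\omega\le C\sqrt L$. Log-concavity of $1-H$ gives $\omega'\le\omega^2/(1-H)$. Hence
$$|H''|=|\omega'|\le C\sqrt L\,\omega\quad\text{on }[y_*,\infty).\tag{17}$$

Let $\Lambda\ge2$ be a large constant, and put
$$\theta=\Lambda\sqrt\tau,\qquad\delta_1=\theta^2\sqrt L.$$
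We take $\Lambda$ large enough that $\delta_1\ge\delta$, and later $c$ small enough that $\theta\sqrt L\le1/3$. Constants in this step do not depend on $\Lambda$.

Fix $y\in[y_*+3\theta,C_1\sqrt L]$, and let
$$M=\sup\{|d_\pm(t,r)|:t\in[0,1],\ |r-y|\le3\theta,\ \text{both signs}\}.$$
By (17), $\omega\le C\omega(y)$ on this window.

*We first bound $d'_\pm$.* We claim that, over any subinterval of $[y-2\theta,y+2\theta]$ of length at least $\delta_1$, the average of $|d_\pm'(t,\cdot)|$ is at most
$$Ct^{-1/4}\{M/\theta+\theta\sqrt L\,\omega(y)\}.\tag{18}$$
Note that $d'=\omega-\psi$. If $t^{1/4}<\theta\sqrt L$, use $|d'|\le\omega+\psi=2\omega-d'$. The average is then at most $C\{\omega(y)+M/\delta_1\}$, which implies the claim.

Otherwise put $h=\theta t^{1/4}$, so that $h\sqrt{L/t}\le1$. For $|r-y|\le2\theta$, inequality (14) gives
$$e^{-Ch\sqrt{L/t}}\,\frac1h\int_{r-h}^r\psi\ \le\ \psi(t,r)\ \le\ e^{Ch\sqrt{L/t}}\,\frac1h\int_r^{r+h}\psi.$$
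Both averages equal $\omega(r)+O(M/h+h\sqrt L\,\omega(y))$. Thus $|d'(t,r)|\le C\{M/h+h\sqrt{L/t}\,\omega(y)\}$, which proves the claim.

*We next integrate (15).* Fix a smooth probability density $k$ supported on $[-1,1]$. For $s\in[0,1]$, $t\in[s,1]$ and $|y_1-y|\le\theta$, set
$$\eta(t)=\delta_1+\sqrt{\tau(t-s)}\le\theta,\qquad\Psi_\pm(t)=\int d_\pm(t,y_1+\eta(t)r)\,k(r)\,dr.$$
Differentiate in $t$ and apply (15). Write $g''=d''+H''$, integrate the term $d''$ by parts against $k$, and use $\psi\le\omega+|d'|$. The average of $|d'|$ then appears with a coefficient at most
$$C\{\tau/\eta+d\eta/dt+\delta t^{-1/2}\}\le C\sqrt{\tau/(t-s)}.$$
By (17) and (18), therefore,
$$\pm\frac{d\Psi_\pm}{dt}\ge-C\delta t^{-1/2}\omega(y)-C(t-s)^{-3/4}\{M/\Lambda+\delta_1\omega(y)\}.$$
By (16), $|\Psi_\pm(1)|\le C\delta\omega(y)+\varepsilon$. Hence
$$\pm\Psi_\pm(s)\le C\{\delta_1\omega(y)+\varepsilon+M/\Lambda\}.$$

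By (16) again, both $g_+(s,y)$ and $g_-(s,y)$ lie between $g_-(s,y+2\delta)-2\varepsilon$ and $g_+(s,y-2\delta)+2\varepsilon$. Use the bound on $\Psi_\pm$ with $y_1=y\mp(2\delta+\delta_1)$, together with the monotonicity of $g_\pm$. This gives
$$|d_\pm(s,y)|\le C\{\delta_1\omega(y)+\varepsilon+M/\Lambda\}.$$

*Finally we absorb $M$.* Put $w(y)=\delta_1\omega(y)+\varepsilon+e^{-(y-y_*)/\theta}$. Let $m<\infty$ be the supremum of $|d_\pm(s,y)|/w(y)$ over $s\in[0,1]$, $y\ge y_*$ and both signs.

For $y\le y_*+3\theta$ the ratio is at most $C$, because $d_\pm$ is bounded. For $y\ge C_1\sqrt L$ it is at most $C$, by (3) and (16). In between, $M\le Cm\,w(y)$. Thus $m\le C+Cm/\Lambda$. Fixing $\Lambda$ large gives $m\le C$.

**Step 6 (Conclusion).** Suppose $H(y)\le4/5$, and put $r=\sqrt L(y-y_*)$. We have $\int_{y_*}^y\omega\ge3/40$. So $\omega\le C\sqrt L$ gives $r\ge1/C$, and (17) gives $\sqrt L\le Ce^{Cr}\omega(y)$. For $\theta\sqrt L$ small, it follows that
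$$e^{-(y-y_*)/\theta}\le CL^{-1/2}\omega(y)\,e^{-r/(2\theta\sqrt L)}\le C\theta^2\sqrt L\,\omega(y)\le C\delta\omega(y).$$
Hence $|d_\pm(0,y)|\le C\{\delta\omega(y)+\varepsilon\}$.

Write $F_V(y)=\mathrm P(\max_j(V_j-a_j)>y)$. By (16) and Lemma A.4(i), for $V=S$ and for $V=Y$,
$$F_V(y+2\delta)-C\{\delta\omega(y)+\varepsilon\}\le H(y)\le F_V(y-2\delta)+C\{\delta\omega(y)+\varepsilon\}.\tag{19}$$

Let $H(y_\gamma)=\gamma$. Convexity of $-\log(1-H)$ and the bound $H(C_1\sqrt L)\le2\varepsilon$ give $\omega(y_\gamma)\ge\gamma/(C\sqrt L)$. Thus $\varepsilon\le C\delta\omega(y_\gamma)$. By (17), on a neighborhood of $y_\gamma$ of radius $1/(C\sqrt L)$ we have
$$H\le4/5,\qquad\omega\le2\omega(y_\gamma),\qquad-H'\ge\omega(y_\gamma)/4.$$
Apply (19) at $y_\gamma+C'\delta$ and $y_\gamma-C'\delta$, with $C'$ large. These points lie in that neighborhood when $c$ is small. Both quantiles in the theorem are then within $(C'+2)\delta$ of $y_\gamma$. ∎

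### A.3. Proof of Theorem 3.2

Put $\xi_i=Z_i/\sqrt n$, $b=K/\sqrt n$, $S=\sum_i\xi_i$ and $\varepsilon=e^{-10L}$. We apply Theorem 3.1 with $2L$ in place of $L$. Let $e_1,\dots,e_n$ be i.i.d. uniform on $[-\sqrt3,\sqrt3]$ and independent of the data. Put $S^e=\sum_ie_i\xi_i$ and $M^e=\max_jS_j^e$.

**Step 1 (Concentration of a smoothed quantile).** Take $\varphi$ with $\beta=1/(30b)$, and fix $\gamma\in\{\alpha-e^{-5L},\alpha+e^{-5L}\}$. Define
$$F(y)=\mathrm E^*\varphi(S^e-y\mathbf 1)-\varepsilon y.$$
Let $F_i$ be the same function with the term $e_i\xi_i$ omitted. Define $\zeta$ and $\zeta_i$ by $F(\zeta)=F_i(\zeta_i)=\gamma$. Since $\|S^e\|\le\sqrt3nb$ and $b$ is small, $|\zeta|\le n$. Write
$$u_j=\mathrm E^*\varphi_j(S^e-\zeta\mathbf 1),\qquad\psi=-F'(\zeta)=\sum_ju_j+\varepsilon.$$

Let $\chi(s)=\mathrm{sign}(s)(\sqrt3-|s|)$. For continuous $h$, Fubini's theorem gives $\mathrm E\int_0^{e_i}h(s)\,ds=\mathrm E[\chi(e_i)h(e_i)]$. Hence
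$$d_i:=F(\zeta)-F_i(\zeta)=\sum_j\xi_{ij}\,\mathrm E^*[\chi(e_i)\varphi_j(S^e-\zeta\mathbf 1)].$$
In particular, $|d_i|\le\sqrt3b\psi$.

The variables $\chi(e_i)$ are independent, centered and bounded by $\sqrt3$. Apply Lemma A.2 to their linear combinations with coefficients of unit Euclidean norm. This gives
$$\sum_i\big(\mathrm E^*[\chi(e_i)\varphi_j(S^e-\zeta\mathbf 1)]\big)^2\le6u_j^2\log(\beta/u_j).$$
By Minkowski's inequality and Lemma A.4(iii), $(\sum_id_i^2)^{1/2}\le Cb\sqrt L\,\psi$.

Since $\log\varphi_j$ is $3\beta$-Lipschitz, $-F_i'\ge\psi/2$ on $[\zeta-4b,\zeta+4b]$. Therefore
$$|\zeta-\zeta_i|\le2|d_i|/\psi\le4b,\qquad\sum_i(\zeta-\zeta_i)^2\le Cb^2L.$$
Lemma A.3 gives $\mathrm P(|\zeta-\mathrm E\zeta|>CbL)\le\varepsilon$.

**Step 2 (Location).** By Step 1 and Lemma A.4(i), with probability at least $1-\varepsilon$,
$$\mathrm P^*(M^e>\mathrm E\zeta+CbL)\le\gamma+e^{-8L},\qquad\mathrm P^*(M^e>\mathrm E\zeta-CbL)\ge\gamma-e^{-8L}.$$
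Taking expectations, the same inequalities hold unconditionally with $e^{-7L}$ in place of $e^{-8L}$.

Unconditionally, $S^e$ is a sum of independent centered vectors bounded by $\sqrt3b$, and it has the covariance of $S$. Theorem 3.1 and Lemma A.1(ii) thus give $|\mathrm E\zeta-c_0(\alpha)|\le CbL$. Using both values of $\gamma$, we obtain, with probability at least $1-2\varepsilon$,
$$\mathrm P^*(M^e>c_0(\alpha)+CbL)<\alpha-\varepsilon,\qquad\mathrm P^*(M^e>c_0(\alpha)-CbL)>\alpha+\varepsilon.\tag{20}$$

**Step 3 (Studentization and change of multipliers).** Let $s_j=\hat\sigma_j/\sigma_j$, so that $s_j^2=\sum_i\xi_{ij}^2-S_j^2/n$. By Bernstein's inequality, with probability at least $1-\varepsilon$,
$$\|S\|\le C\sqrt L,\qquad\max_j|s_j-1|\le Cb\sqrt L\le1/2.\tag{21}$$

Fix data satisfying (20) and (21). Put $\hat\xi_{ij}=(\xi_{ij}-S_j/n)/s_j$, so that $\|\hat\xi_i\|\le4b$. Then
$$\sum_ie_i\hat\xi_{ij}-S_j^e=(1-s_j)\sum_ie_i\hat\xi_{ij}-\frac{S_j}n\sum_ie_i.$$
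By Hoeffding's inequality, with conditional probability at least $1-\varepsilon$ this is at most $CbL$ in absolute value for every $j$. So the conditional $(1-\alpha)$-quantile of $\max_j\sum_ie_i\hat\xi_{ij}$ is within $CbL$ of $c_0(\alpha)$.

Given the data, $W^{MB}$ is normal with covariance $\sum_i\hat\xi_i\hat\xi_i^T$, which has unit diagonal. Both $\sum_ie_i\hat\xi_i$ and $W^{EB}$ have this covariance, and both are sums of independent centered vectors bounded by $Cb$. Two conditional applications of Theorem 3.1 prove (1).

**Step 4 (Size).** On the event (21), $|\bar T-\max_jS_j|\le CbL$. Let $H$ be as in Lemma A.1. By (1) and Theorem 3.1,
$$H(c_0(\alpha)+CbL)-2e^{-2L}\le\mathrm P(\bar T>c^B(\alpha))\le H(c_0(\alpha)-CbL)+2e^{-2L}.$$
Lemma A.1(i) and $e^{-2L}\le\alpha/n$ give (2). ∎

### A.4. Proof of Theorem 3.3

From now on $L=\log(pn)$ and $\delta=KL/\sqrt n$. We may assume that $\rho=\delta\sqrt L$ is below a small constant, since otherwise Theorems 3.3 and 3.4 are trivial. Write $t_j=\sqrt n(\hat\mu_j-\mu_j)/\hat\sigma_j$.

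**Lemma A.5.** *Assume (E) or (M). On an enlarged probability space there exist:*

- *a sum $S$ as in Theorem 3.1, with $b=CK/\sqrt n$;*
- *a random variable $\hat\rho\ge\rho$, independent of $S$, with $\mathrm E\hat\rho\le C\rho$.*

*They have the following property. Let $H_J(y)=\mathrm P(\max_{j\in J}Y_j>y)$, where $Y\sim N(0,\mathrm{Cov}(S))$. Let $\mathcal J$ be a family of at most $p+2$ nonempty index sets, possibly depending on $\hat\rho$. Then, with probability at least $1-C\rho$,*
$$\max_j|t_j-S_j|\le\hat\rho/\sqrt L,\qquad\max_j|\sigma_j/\hat\sigma_j-1|\le\hat\rho/L,\tag{22}$$
$$|H_J(c_J^B(\gamma))-\gamma|\le\hat\rho\qquad\text{for all }J\in\mathcal J,\ \gamma\in(0,1/2].\tag{23}$$

*Proof.* **Step 1 (Truncation).** We construct i.i.d. vectors $\tilde Z_i$ with $\|\tilde Z_i\|\le K$, and write $d_i=(Z_i-\tilde Z_i)/\sqrt n$.

Under (E), let $I=\{i:\|Z_i\|>K\}$. Put $\tilde Z_i=Z_i$ for $i\notin I$. For $i\in I$, let $\tilde Z_i$ be a fresh draw from the law of $Z_1$ given $\|Z_1\|\le K$. Set
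$$r_i=2n^{-1/2}\|Z_i\|1\{i\in I\},\qquad\Gamma=\Big(L\sum_ir_i^2\Big)^{1/2}.$$
Then $(\tilde Z_i)$ is independent of $(r_i)$, $\|d_i\|\le r_i$, and $\mathrm E\Gamma\le2\delta$. The count $|I|$ is binomial with mean at most $L$. So with probability at least $1-1/n$ we have $|I|\le CL$, and hence $\sum_ir_i\le C\Gamma$.

Under (M), let $\tilde Z_{ij}$ be $Z_{ij}$ clipped to $[-K,K]$, and put $\Gamma=0$. The variable $V_{ij}=(|Z_{ij}|-K)_+(\log n)/K$ satisfies $\mathrm P(V_{ij}>x)\le n^{-2}e^{-2x}$, so $\mathrm Ee^{V_{ij}}\le1+n^{-2}$. By Markov's inequality and a union bound, $\max_j\sum_i|d_{ij}|\le2\delta/\log n$ with probability at least $1-1/n$.

In both cases, the mean $m_j$ and standard deviation $\tau_j$ of $\tilde Z_{1j}$ satisfy
$$\sqrt n|m_j|\le C\delta,\qquad|\tau_j-1|\le\{\mathrm E(Z_{1j}-\tilde Z_{1j})^2\}^{1/2}\le C\delta/\sqrt L.$$
Define $S_j=\sum_i(\tilde Z_{ij}-m_j)/(\tau_j\sqrt n)$. Put $\hat\delta=\delta+\Gamma$ and $\hat\rho=C_3\sqrt L\,\hat\delta$, with $C_3$ large.

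We work on the event where the preceding bounds hold, (21) holds for the truncated data, and $\sqrt L\,\hat\delta$ is below a small constant. It has probability at least $1-C\rho$.

**Step 2 (The statistics).** We have $\max_j\sum_i|d_{ij}|\le C\hat\delta$. Let $s_j=\hat\sigma_j/\sigma_j$, and let $\tilde s_j$ be the sample standard deviation of $(\tilde Z_{ij})_i$. Then
$$|s_j^2-\tilde s_j^2|\le\frac{4K}{\sqrt n}\sum_i|d_{ij}|+\Big(\sum_i|d_{ij}|\Big)^2\le\frac{C\hat\delta}{\sqrt L}.$$
Thus $s_j$, $\tilde s_j$ and $\tau_j$ are all within $C\hat\delta/\sqrt L$ of one. Since $s_jt_j=\tau_jS_j+\sqrt nm_j+\sum_id_{ij}$, we obtain (22).

**Step 3 (The bootstrap).** Here $\mathrm P^*$ conditions on both samples. Let $N_i$ be the number of times index $i$ is resampled. Put $e_i=\epsilon_i-n^{-1}\sum_k\epsilon_k$ for MB, and $e_i=N_i-1$ for EB. If $\tilde W$ is the bootstrap vector of the truncated data, then
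$$s_jW_j^B=\tilde s_j\tilde W_j+\sum_ie_id_{ij}.$$
With conditional probability at least $1-1/n$, we have $\|\tilde W\|\le C\sqrt L$, and hence $\|W^B-\tilde W\|\le C\hat\delta+2\|\sum_ie_id_i\|$.

We claim that there is a conditional copy $W'$ of $\tilde W$, and a variable $\Theta\ge0$ conditionally independent of $W'$, such that
$$\mathrm P^*(\|W^B-W'\|>\Theta)\le C/n,\qquad\mathrm E^*\Theta\le C\hat\delta.\tag{24}$$

Under (M), $\max_i|e_i|\le C\log n$ with probability at least $1-1/n$. Under (E) with MB, each $\sum_ie_id_{ij}$ is centered normal with variance at most $\Gamma^2/L$. In these cases take $W'=\tilde W$ and $\Theta=C\hat\delta$.

Under (E) with EB, $\|\sum_ie_id_i\|\le\sum_i(N_i+1)r_i$. Generate each resampled index from three independent variables: a coin with success probability $|I|/n$, a uniform element of $I$ used on success, and a uniform element of $I^c$ used on failure. Form a second resample by redrawing the coins and the elements of $I$, while keeping the elements of $I^c$. Compute $W'$ from this resample and the truncated data.

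Then $W'$ is independent of $(N_i)_{i\in I}$. With probability at least $1-1/n$, the two resamples differ in at most $CL$ places, so $\|W'-\tilde W\|\le C\delta$. Thus (24) holds with $\Theta=C\hat\delta+2\sum_iN_ir_i$.

Now apply (1) to the truncated data, for each $J\in\mathcal J$ and each level in $(0,2/3]$ that is a multiple of $1/n$. Coordinates may be repeated to keep the dimension equal to $p$. This is legitimate because $\mathcal J$ is independent of the truncated data. By a union bound and Lemma A.1(iii), with probability at least $1-1/n$,
$$\Big|\mathrm P^*\Big(\max_{j\in J}W'_j>y\Big)-H_J(y)\Big|\le C\rho\qquad\text{whenever }J\in\mathcal J,\ H_J(y)\le0.65.\tag{25}$$

Suppose $H_J(y)\le0.6$. Then for every real $x$,
$$\Big|\mathrm P^*\Big(\max_{j\in J}W'_j>y+x\Big)-H_J(y)\Big|\le C(\rho+\sqrt L|x|).$$
Indeed, $H_J$ is $C\sqrt L$-Lipschitz, and the bound is trivial if $H_J(y+x)>0.65$. Conditioning on $\Theta$ in (24) gives $|\mathrm P^*(\max_{j\in J}W_j^B>y)-H_J(y)|\le C\sqrt L\,\hat\delta$. This implies (23). ∎

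To prove the theorem, put $\pi_J^\pm=H_J(\max_{j\in J}(\pm S_j))$. We omit $J$ when it is the full index set. By Theorem 3.1 and Lemma A.1(iii), for fixed $J$, $0<\gamma\le1/2$ and $x\ge\rho$,
$$\mathrm P(\pi_J^\pm\le\gamma+x)\le\gamma+Cx,\qquad\mathrm P(\pi_J^\pm<\gamma-x)\ge\gamma-Cx.\tag{26}$$
On the event of Lemma A.5, $|H(\bar T)-\pi^+|\le C\hat\rho$ and $|H(c^B(\alpha))-\alpha|\le\hat\rho$. Hence
$$\pi^+<\alpha-C\hat\rho\ \Longrightarrow\ \bar T>c^B(\alpha)\ \Longrightarrow\ \pi^+\le\alpha+C\hat\rho.$$
Apply (26) conditionally on $\hat\rho$ and take expectations. This gives $|\mathrm P(\bar T>c^B(\alpha))-\alpha|\le C\rho$, from which both assertions follow. ∎

### A.5. Proof of Theorem 3.4

We keep the notation of Section A.4. By Markov's inequality, $\hat\rho<1/2-\alpha$ except with probability $C\rho/(1-2\alpha)$. On this event define
$$c_*=H^{-1}(\beta_n+\hat\rho)\in(0,C\sqrt L],\qquad J=\{j:\sqrt n\mu_j/\sigma_j>-c_*\}.$$
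Apply Lemma A.5 to the family consisting of the full set, all singletons, and $J$ if it is nonempty. We work on the resulting event.

By (23), $c^B(\beta_n)\ge c_*$. By (23) for singletons, $c^B_{\{j\}}(\alpha-2\beta_n)>0$ for every $j$. So every critical value at level $\alpha-2\beta_n$ is nonnegative. Under $H_0$, a rejection falls into one of three cases.

1. *Some $j\notin J$ has $\hat\mu_j>0$.* Then $t_j>c_*\sigma_j/\hat\sigma_j$. By (22), $\pi^+\le\beta_n+C\hat\rho$.
2. *Some $j\in J$ is not in $\hat J$.* Then $-t_j>2c_*-c_*\sigma_j/\hat\sigma_j$. By (22), $\pi^-\le\beta_n+C\hat\rho$.
3. *Neither occurs.* Then $T>0$ is attained in $J$, and $J\subset\hat J$. So $\max_{j\in J}t_j>c_J^B(\alpha-2\beta_n)$. By (22) and (23), $\pi_J^+\le\alpha-2\beta_n+C\hat\rho$.

Apply (26) conditionally on $\hat\rho$, which fixes $J$, and add the three probabilities. This proves the upper bound.

On the same event, $c^{B,2S}(\alpha)\le c^B(\alpha-2\beta_n)$. The lower bound thus follows from Theorem 3.3. ∎

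### A.6. Proof of Theorem 4.1

Here constants may depend on $\alpha$ and $a$. Since $\rho\le c$, we may assume that $n$ is large. Put
$$p_0=\lfloor\sqrt p\rfloor,\qquad m=\tfrac14\log p_0\asymp L,\qquad s=\frac K{2\sqrt n},\qquad\nu=\frac\rho K+\rho^2.$$

Let $\eta_{ik}$ and $\zeta_{il}$, for $k,l\le p_0$, be Rademacher variables. Let $\iota_i$ be Bernoulli with mean $m/n$. All these variables are independent. Define
$$X_{i,(k,l)}=\eta_{ik}+\tfrac K2\,\iota_i\zeta_{il},$$
and repeat coordinates to reach dimension $p$. The variances are at least one, so the stated bounds on $Z_1$ hold for $K\ge2$. Write
$$I=\{i:\iota_i=1\},\qquad N=\max_l\sum_{i\in I}\zeta_{il},\qquad M=\max_kn^{-1/2}\sum_i\eta_{ik}.$$
The rare observations raise $T$ by about $s|I|$. We show that they raise the critical value by at most about $0.8s|I|$.

**Step 1 (The unperturbed problem).** Let $H=1-\Phi^{p_0}$, $y_0=H^{-1}(\alpha)$ and $f_0=-H'(y_0)$. Mills' inequality gives $f_0\ge\alpha(1-\alpha)y_0$, so $f_0\asymp\sqrt L$. Direct differentiation and Lemma A.1(i) give $|H''|\le CL$ on $\{H\le0.65\}$.

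Theorem 3.1, Lemma A.1(iii) and Taylor's formula give
$$|\mathrm P(M>y_0+x)-\alpha+f_0x|\le C(\rho/K+Lx^2)\qquad\text{for all }x\in\mathbb R.\tag{27}$$
When $H(y_0+x)>0.65$ this is trivial, because then $Lx^2\ge1/C$.

Let $W^\eta$ be the maximum of the bootstrap vector computed from $(\eta_{ik})$. As in (25), with probability at least $1-1/n$ the conditional law of $W^\eta$ also satisfies (27).

**Step 2 (The critical value).** Outside an event of probability $C/n$, we have $|I|\le CL$ and $\max_k|\sum_i\eta_{ik}|\le C\sqrt{nL}$. Since $\eta_{ik}^2=1$, all sample variances, for both $X$ and $\eta$, are then $1+O(K^2L/n)$. Hence
$$T\ge M+sN-C\nu/\sqrt L.$$

Put $\Theta=s\sum_{i\in I}|\epsilon_i|$ for MB, and $\Theta=s\sum_{i\in I}|N_i-1|$ for EB. With conditional probability at least $1-C/n$, the bootstrap vector of $\eta$ has norm at most $C\sqrt L$, $\Theta\le C\delta$, and $|\sum_i\epsilon_i|\le C\sqrt{nL}$. On this event,
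$$\max_jW_j^B\le W^\eta+\Theta+C\nu/\sqrt L.$$

We may replace $W^\eta$ here by a conditional copy independent of $\Theta$. For MB, redraw $(\epsilon_i)_{i\in I}$. For EB, use the second resample from the proof of Lemma A.5. In either case, with conditional probability at least $1-C/n$, this changes $W^\eta$ by at most $CL/\sqrt n\le C\nu/\sqrt L$.

We have $\mathrm E|\epsilon_i|=\sqrt{2/\pi}<0.8$ and $\mathrm E|N_i-1|=2(1-1/n)^n<0.8$. So $\mathrm E^*\Theta\le0.8s|I|$, and also $L\,\mathrm E^*\Theta^2\le C\rho^2$. For $0\le x\le s|I|+\delta$, the analogue of (27) now gives
$$\mathrm P^*\Big(\max_jW_j^B>y_0+x\Big)\le\alpha-f_0(x-0.8s|I|)+C\nu.$$
Since $\nu/\rho$ is small, it follows that
$$c^B(\alpha)\le y_0+0.8s|I|+C\nu/\sqrt L.$$

**Step 3 (The rejection probability).** The pair $(N,I)$ is independent of $M$. Also $|N|\le|I|$ and $\mathrm E|I|^2\le CL^2$. By Step 2 and (27),
$$\mathrm P(T>c^B(\alpha))\ge\alpha+f_0s\,\mathrm E[N-0.8|I|]-C\nu.$$
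Given $I$ with $|I|\le2m$, we have $N=|I|$ except with probability $(1-2^{-|I|})^{p_0}\le e^{-\sqrt{p_0}}$. Moreover, $\mathrm E[|I|1\{|I|>2m\}]=o(m)$. Thus $\mathrm EN\ge0.9m$ for large $n$.

The right side is therefore at least $\alpha+\rho/C-C\rho(1/K+\rho)$. Take $K_0$ large and $c$ small. ∎

### A.7. Proof of Corollary 4.1

The upper bounds follow from Theorem 3.3 and Comment 3.2. For the lower bounds, apply Theorem 4.1 with
$$K=\bar B,\qquad K=\bar B\{\tfrac12\log(n/L)\}^{1/r},\qquad K=\tfrac12\bar B(n/L)^{1/q},$$
respectively. When the rate is small, $L\le n^{1/3}$ and $n$ is large, so $K\ge K_0$.

In the second case, $\mathrm E\exp(|Z_{1j}/\bar B|^r)\le e^{1/2}+(L/n)^{1/2}\le2$. In the third, $\mathrm E\|Z_1\|^q\le1+(\bar B/2)^q\le\bar B^q$. Each distribution thus belongs to its class.

Finally, suppose $\bar B$ is fixed and the rate stays away from zero along a subsequence. Along it, choose $p'\le p$ for which the rate converges to a sufficiently small positive constant. Then $p'\ge n^a$ eventually. Use the example in dimension $p'$ and repeat coordinates. Its size distortion does not tend to zero. ∎
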